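\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\Fh}{\mathfrak{h}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\CLE}{\mathrm{CLE}}
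\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\avg}[1]{\langle #1\rangle_N}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{The topology of a mating of trees determines\\ its conformal structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Duplantier, Miller and Sheffield showed that a correlated pair of continuum random trees determines a $\gamma$-Liouville quantum gravity surface decorated by a space-filling $\SLE_{\kappa'}$, where $\kappa'=16/\gamma^2$. We show, for every $\gamma\in(0,2)$, that the conformal structure depends only on the topology of the gluing. The metrics of the trees and the time parameterization can both be discarded. Equivalently, there is a set of curves of full measure such that any homeomorphism, even a local one, which takes one of them to a reparameterization of another is conformal or anticonformal.

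The proof gives a formula for the Dirichlet energy in terms of the topological mating. It identifies the conformal embedding, among all homeomorphisms onto the plane, as the one with the least quadratic variation per unit area. We also show that a.s.\ no two distinct pieces of the mating are isomorphic.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec::intro}

The mating-of-trees theorem \cite{DMS} encodes a Liouville quantum gravity (LQG) surface, decorated by a space-filling Schramm--Loewner evolution ($\SLE$), by two continuum random trees (CRTs). Its central assertion is that the trees determine the decorated surface, and in particular its conformal structure. The trees are metric measure spaces: their metrics record quantum length and their measures record quantum area. The purpose of this paper is to show that neither is needed in order to find the conformal structure.

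Throughout, $\gamma\in(0,2)$, $\kappa=\gamma^2$ and $\kappa'=16/\gamma^2$. Informally, our results are the following.
\begin{enumerate}
\item Forget everything about the trees except which points are glued to which. What remains determines $\gamma$, and it determines the $\SLE$ curve up to a similarity and a time change. See Theorems~\ref{thm::main} and~\ref{thm::local}.
\item The Dirichlet energy, and with it the conformal structure, is given by an explicit formula in these topological data. See Theorem~\ref{thm::formula}.
\item No piece of the gluing pattern, however small, occurs twice. See Theorem~\ref{thm::pieces}.
\end{enumerate}
We recall the setting in Section~\ref{subsec::setting} and state the results in Sections~\ref{subsec::rigidity} and~\ref{subsec::formula}. The comparison with earlier work is deferred to Section~\ref{sec::background}.

\subsection{Topological and conformal matings}
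\label{subsec::setting}

Let $(\C,h,0,\infty)$ be a $\gamma$-quantum cone with area measure $\mu_h$. Let $\eta'$ be an independent whole-plane space-filling $\SLE_{\kappa'}$ from $\infty$ to $\infty$, reparameterized by $\mu_h$ so that $\eta'(0)=0$. Let $L_t$ and $R_t$ be the changes, relative to time $0$, in the quantum lengths of the left and right boundaries of $\eta'((-\infty,t])$. Then $(L,R)$ is a correlated Brownian motion \cite[Theorem~1.9]{DMS}, and it a.s.\ determines $(h,\eta')$ up to rotation \cite[Theorem~1.11]{DMS}.

For $s\le t$, write $s\sim_L t$ (and $t\sim_L s$) if $L_s=L_t=\min_{[s,t]}L$. Define $\sim_R$ in the same way. The two trees are the quotients of $\R$ by these relations. Let $\equiv$ be the equivalence relation that they generate together, and let $X=\R/\!\equiv$. It is a.s.\ the case that
\begin{equation}
\label{eqn::compatible}
s\equiv t\quad\text{if and only if}\quad \eta'(s)=\eta'(t),
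\end{equation}
and that $\eta'$ induces a homeomorphism $X\to\C$ \cite[Lemma~8.15 and Theorem~8.18]{DMS}. We call this homeomorphism the {\bf conformal embedding}.

By the {\bf topological mating} we mean the pair $(\R,\equiv)$ viewed modulo homeomorphisms of $\R$. It is a topological plane with an unparameterized space-filling curve. It carries no lengths and no areas.

\subsection{Rigidity}
\label{subsec::rigidity}

We use tildes for the objects associated with a second sample, whose parameter is $\wt\gamma$.

\begin{theorem}
\label{thm::main}
For each $\gamma\in(0,2)$ there is an event $\Omega_\gamma$ of probability one with the following property. Take any two outcomes $(h,\eta')\in\Omega_\gamma$ and $(\wt h,\wt\eta')\in\Omega_{\wt\gamma}$, and any homeomorphism $\sigma\colon\R\to\R$. Then the following are equivalent.
\begin{enumerate}[(i)]
\item For all $s,t\in\R$, we have $s\equiv t$ if and only if $\sigma(s)\mathrel{\wt\equiv}\sigma(t)$.
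\item There exist $a\neq0$ and $b$ in $\C$ such that $\wt\eta'\circ\sigma=a\eta'+b$ or $\wt\eta'\circ\sigma=a\ol{\eta'}+b$.
\end{enumerate}
If these hold, then $\gamma=\wt\gamma$. If in addition $\sigma$ is increasing and takes $\sim_L$ to $\sim_{\wt L}$, then the first alternative in~(ii) occurs.
\end{theorem}

We emphasize that the statement holds outcome by outcome, and so under every coupling of the two samples. No regularity is assumed of $\sigma$.

\begin{remark}
Theorem~\ref{thm::main} contains \cite[Theorem~1.11]{DMS}. Indeed, if two outcomes have the same $(L,R)$, we can take $\sigma$ to be the identity and obtain $\wt\eta'=a\eta'$. The map $z\mapsto az$ then takes $\mu_h$ to $\mu_{\wt h}$, and the measure determines the field \cite{BSS}.

The theorem also describes exactly what the topological mating remembers. By~\eqref{eqn::compatible} it is a function of the unparameterized curve, which is independent of $h$. Thus the information in $(L,R)$ splits in two: the topology of the gluing gives the curve and says nothing about the field, and the time parameterization then gives the field.
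\end{remark}

Theorem~\ref{thm::main} follows from a local statement. Let $U,\wt U\subseteq\C$ be non-empty and open. A homeomorphism $\phi\colon U\to\wt U$ is a {\bf conjugacy} from $\eta'$ to $\wt\eta'$ if there is a homeomorphism $\sigma\colon(\eta')^{-1}(U)\to(\wt\eta')^{-1}(\wt U)$ such that $\phi\circ\eta'=\wt\eta'\circ\sigma$ on $(\eta')^{-1}(U)$. This notion does not depend on how the curves are parameterized. We allow $\sigma$ to permute and to reverse the intervals on which it is defined.

\begin{theorem}
\label{thm::local}
For any two outcomes in $\Omega_\gamma$ and $\Omega_{\wt\gamma}$, every conjugacy from $\eta'$ to $\wt\eta'$ is conformal or anticonformal on each component of its domain. If a conjugacy exists, then $\gamma=\wt\gamma$.
\end{theorem}

The field plays no role in Theorem~\ref{thm::local}. The theorem therefore also applies to the finite-volume mating of \cite{MSspheres} and the Euclidean mating of \cite{HS}, which involve the same curve. It has the following consequence for ordinary $\SLE$ in its space-filling phase.

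\begin{corollary}
\label{cor::chordal}
For each $\kappa'\ge8$ there is a set of curves in $\ol\HH$ from $0$ to $\infty$, of full measure for chordal $\SLE_{\kappa'}$, with the following property. If a homeomorphism $\phi$ of $\ol\HH$ takes a curve in the set for $\kappa'$ to a reparameterization of a curve in the set for $\wt\kappa'$, then $\kappa'=\wt\kappa'$ and $\phi(z)=az$ or $\phi(z)=-a\ol z$ for some $a>0$.
\end{corollary}

Let $J,\wt J$ be compact intervals of positive length. An increasing homeomorphism $\sigma\colon J\to\wt J$ is an {\bf isomorphism} if it takes the restrictions of $\sim_L$ and $\sim_R$ to $J$ onto the restrictions of $\sim_{\wt L}$ and $\sim_{\wt R}$ to $\wt J$, respectively.

\begin{theorem}
\label{thm::pieces}
It is a.s.\ the case that every isomorphism from a mating to itself is the identity map of an interval. Between two independent matings there is a.s.\ no isomorphism.
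\end{theorem}

\subsection{A formula for the conformal structure}
\label{subsec::formula}

Theorem~\ref{thm::main} says that the conformal structure is a function of the topological mating. We now give the function.

Let $U\subseteq X$ be open and relatively compact, and let $T\subseteq\R$ be its preimage. A continuous function $f\colon U\to\R$ can be viewed as a function on $T$. A {\bf clock} is a finite, non-atomic Borel measure on $T$ with full support. Given a clock $m$, let $I(t,\eps)$ be the closed interval in $T$ with left endpoint $t$ and $m$-mass $\eps$, if there is one. Writing $\osc$ for the supremum minus the infimum, we set
\begin{equation}
\label{eqn::variation}
\CV_m(f)=\liminf_{\delta\to0}\frac{1}{\log\delta^{-1}}\int_\delta^1\left(\frac1\eps\int\osc\big(f;I(t,\eps)\big)^2\,m(dt)\right)\frac{d\eps}{\eps}.
\end{equation}
The inner integral is over those $t$ for which $I(t,\eps)$ exists. The expression in parentheses is the sum of the squared oscillations of $f$ over consecutive intervals of mass $\eps$, averaged over the position of the intervals. Thus $\CV_m(f)$ is a quadratic variation of $f$ along the curve.

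The topological mating has no preferred clock. We remove the choice by taking a limit along the directed set of all clocks:
\begin{equation}
\label{eqn::energy}
\CE_U(f)=\inf_{m_0}\ \sup_{m\ge m_0}\ \CV_m(f).
\end{equation}
For complex-valued $\psi$, we put $\CE_U(\psi)=\CE_U(\re\psi)+\CE_U(\im\psi)$. These quantities are unchanged by homeomorphisms of $T$. This includes those which reverse intervals, because the map from the left endpoint of $I(t,\eps)$ to its right endpoint preserves $m$. In particular, $\CE$ depends only on the topological mating.

In the next statement we identify $X$ with $\C$ using the conformal embedding, and $|\cdot|$ denotes Lebesgue measure. The Dirichlet integral of a function is $+\infty$ unless its distributional gradient is in $L^2$.

\begin{theorem}
\label{thm::formula}
There is a constant $c=c(\gamma)\in(0,\infty)$ such that, on $\Omega_\gamma$, the following hold for every bounded open set $U$.
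\begin{enumerate}[(i)]
\item For every continuous $f\colon U\to\R$ we have $\CE_U(f)\ge c\int_U|\nabla f|^2$. Equality holds if $f$ is the restriction of a function in $C^1(\C)$.
\item For every compact $A\subseteq U$, the conformal capacity of $A$ in $U$ is equal to
\[ c^{-1}\inf\{\CE_U(f): f\in C_c(U),\ f\ge1\text{ on }A\}.\]
\item For every continuous injection $\psi\colon U\to\C$ we have $\CE_U(\psi)\ge2c\,|\psi(U)|$. If equality holds and both sides are finite, then $\psi$ is conformal or anticonformal on each component of $U$.
\end{enumerate}
Consequently, among all homeomorphisms $\psi\colon X\to\C$, those which minimize $\CE_U(\psi)/|\psi(U)|$ for every $U$ are exactly the compositions of the conformal embedding with similarities and reflections.
\end{theorem}

The constant $c$ is the expected squared horizontal width of a segment of $\eta'$ which starts from $0$ and has unit Euclidean area.

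\subsection{Outline}

Section~\ref{sec::background} discusses earlier work. In Section~\ref{sec::prelim} we list the results about $\SLE$ that we use, and we isolate a deterministic regularity property that the curve a.s.\ has. Section~\ref{sec::energy} is the core of the paper: it computes $\CV_m$ for a regular curve and every sufficiently large clock. Section~\ref{sec::determine} contains the proofs of the results stated above. We end with some open questions in Section~\ref{sec::questions}.

\section{Background and motivation}
\label{sec::background}

\subsection{Earlier reconstruction theorems}

The law of $(L,R)$ is completely known. The correlation was found in \cite{DMS} for $\kappa'\le8$ and in \cite{GHMS} for $\kappa'>8$, and the variance was found in \cite{ARS}. What has remained open to improvement is the second half of the mating-of-trees theorem, the reconstruction of the surface.

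The proof in \cite{DMS} resamples small pieces of the surface given their boundary lengths. It uses conformal removability and the Efron--Stein inequality. Gwynne, Miller and Sheffield \cite{GMS} made the reconstruction explicit, as a limit of Tutte embeddings of the adjacency graphs of cells of equal quantum area. Holden and Sun \cite{HS} proved an analog in which lengths and areas are Euclidean.

The closest result to ours is due to Borga and Gwynne \cite[Section~1.2]{BG}. Building on \cite{GMS}, they show that the set $\{(s,t):\eta'(s)=\eta'(t)\}$ determines the curve-decorated surface up to reflection, when $\eta'$ is parameterized by the area measure of an independent quantum sphere. This removes the need for boundary lengths. The parameterization is still used, because it supplies a decomposition into cells that is known to homogenize. Theorem~\ref{thm::main} removes it. Equivalently, the parameterization may be arbitrary, and may be chosen by an adversary who has seen the curve.

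\subsection{The topology of SLE and other rigidity results}

A single CRT has no topological information at all: it is a.s.\ homeomorphic to a fixed tree \cite{CH,BT}. Yearwood \cite{Yearwood} showed that the situation is different for $\SLE_{\kappa'}$ with $\kappa'>4$. Two independent samples are a.s.\ not related by a homeomorphism, so that the topological type is random. Theorem~\ref{thm::main} and Corollary~\ref{cor::chordal} show that, for the space-filling curves, the type is a complete invariant. The second half of Theorem~\ref{thm::pieces} is a local counterpart of Yearwood's theorem.

McEnteggart, Miller and Qian \cite{MMQ} proved that a homeomorphism between two non-space-filling $\SLE$ curves is conformal, provided that it is conformal off the curve. For space-filling curves that hypothesis is empty, and their result does not cover this case. Miller and Tian \cite{MT} proved that the Brownian sphere is rigid under quasisymmetric maps. Their argument first establishes quasiconformality and then studies the map near a typical point. Ours has a similar outline, but it starts from a map about which nothing quantitative is known.

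\subsection{Ideas of the proof}

Suppose that the same topological mating has two embeddings, in each of which the curve looks like an $\SLE$. The two Euclidean area measures give two clocks, which a priori could be mutually singular. We use their \emph{sum} as a clock. In each embedding, a cell of mass $\eps$ then has area at most $\eps$. It may have much smaller area, and it may be located where the curve is unusually thin. Lemma~\ref{lem::moment} shows that the gain from the first effect outweighs the loss from the second. It follows that~\eqref{eqn::variation} computes the Dirichlet energy of both embeddings at once, and so they have the same conformal structure.

The other ingredients are classical in spirit. The proof of Lemma~\ref{lem::sobolev} is a length--area argument of the kind used in \cite{Cannon,HK,Ntalampekos}. The functional~\eqref{eqn::variation} is modeled on approximate energies such as those of \cite{KS}. The comparison of energy with area is the one familiar from the Plateau problem. The importance of the squared diameter of a cell divided by its area is also central to \cite{GMS}.

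\section{Preliminaries}
\label{sec::prelim}

\subsection{Space-filling SLE}
\label{subsec::facts}

We use the following known results. None of them relies on \cite[Theorem~1.11]{DMS}.

\begin{enumerate}[(S1)]
\item \emph{Construction} (\cite{IG4}; see also \cite[Section~1.4.1]{DMS}). Let $\chi=2/\gamma-\gamma/2$ and let $\Fh$ be a whole-plane Gaussian free field modulo $2\pi\chi$. For $q\in\Q^2$, the field a.s.\ determines two flow lines $\eta_q^L,\eta_q^R$ from $q$ to $\infty$, each a whole-plane $\SLE_\kappa(2-\kappa)$. The curve $\eta'$ visits $q$ exactly once, at a time $\tau_q$. We have $\tau_q<\tau_{q'}$ if and only if $\eta_q^L$ merges into $\eta_{q'}^L$ on its right side. The images of $(-\infty,\tau_q]$ and $[\tau_q,\infty)$ intersect in $\eta_q^L\cup\eta_q^R$. The unparameterized curve is determined by $\Fh$, and replacing $\Fh$ by $\Fh(a\,\cdot)$ for a fixed $a>0$ a.s.\ replaces $\eta'$ by $a^{-1}\eta'$. The curve is continuous, proper and onto, and every segment of it has non-empty interior.

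\item \emph{Markov property} (same references). Given the curve up to time $\tau_q$, its future consists of a chordal space-filling $\SLE_{\kappa'}$ in each component of the complement of its past. For $\kappa'\ge8$ there is one component and the future is an ordinary chordal $\SLE_{\kappa'}$. Each fixed point outside the past is a.s.\ visited exactly once.

\item \emph{Area parameterization.} Let $\eta$ be $\eta'$ reparameterized so that $\eta(0)=0$ and $|\eta([s,t])|=t-s$. Its law is invariant under rotations and under $\eta\mapsto a\eta(a^{-2}\,\cdot)$, and it has stationary increments \cite[Lemma~2.3]{HS}. The diameter of $\eta([-1,1])$ has finite moments of all orders \cite[Theorem~1.2]{HY}.

\item \emph{The trees} (\cite[Section~8.2]{DMS}). In addition to~\eqref{eqn::compatible}, the following hold a.s. The flow line $\eta_q^L$ is traced by $\eta'$ at the record minimum times of $L|_{[\tau_q,\infty)}$. At each local minimum time of $L$, the curve is at a point where two such flow lines merge, and this point is visited exactly three times.

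\item \emph{Dimension.} A.s., every non-trivial segment of $\eta_q^L$ or $\eta_q^R$ has Hausdorff dimension $1+\kappa/8$. This is Beffara's theorem \cite{Beffara}, transferred to $\SLE_\kappa(2-\kappa)$ by local absolute continuity.
\end{enumerate}

The times $\tau_q$ are dense. By (S1), the set of multiple points of $\eta'$ is therefore the union of the flow lines $\eta_q^L,\eta_q^R$ with their starting points removed. By (S5), a.s.\ for every non-empty open set $U$,
\begin{equation}
\label{eqn::dimension}
\dim\{z\in U: z\text{ is a multiple point of }\eta'\}=1+\gamma^2/8.
\end{equation}

\subsection{Regular curves}

An {\bf area-parameterized curve} is a continuous proper surjection $\eta\colon\R\to\C$ with $|\eta(J)|=|J|$ for every compact interval $J$.

\begin{lemma}
\label{lem::area}
If $\eta$ is area-parameterized, then the images of two intervals with disjoint interiors intersect in a null set. Moreover, $|\eta^{-1}(B)|=|B|$ for every Borel set $B\subseteq\C$.
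\end{lemma}
\begin{proof}
For adjacent compact intervals the first claim follows from additivity of length. The general case follows by enlarging one interval. Hence $|\eta(K)|=|K|$ for finite unions of compact intervals, and by decreasing limits for all compact $K$. Taking $K=\eta^{-1}(B)$ gives the second claim for compact $B$, which suffices.
\end{proof}

Let $(x_r)_{r\ge0}$ be a measurable family in a Polish space. We say that it {\bf equidistributes} to a random variable $x$ if
\[ \frac1N\int_0^NF(x_r)\,dr\to\E[F(x)]\quad\text{as}\quad N\to\infty \]
for every bounded continuous $F$. We will use two standard consequences. First, if $F\ge0$ is continuous but unbounded, then the lower limit of the left side is at least $\E[F(x)]$. Second, if maps $\Lambda_r$ converge to a continuous map $\Lambda$ uniformly on compact sets, then by tightness $\Lambda_r(x_r)$ equidistributes to $\Lambda(x)$.

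We give $C(\R,\C)$ the topology of local uniform convergence. For $\eta\in C(\R,\C)$ we write
\[ \eta_{t,r}(s)=e^{r/2}\big(\eta(t+e^{-r}s)-\eta(t)\big)\quad\text{and}\quad Y_r(t)=\diam\eta_{t,r}([-1,1]).\]

\begin{definition}
\label{def::regular}
Let $W$ be a random element of $C(\R,\C)$ with $W(0)=0$. Assume that its law is invariant under rotations and under $W\mapsto W_{0,r}$, and that
\[ c:=\E\big[\osc(\re W;[0,1])^2\big]>0\quad\text{and}\quad c':=\E\big[\diam(W([0,1]))^2\big]<\infty.\]
An area-parameterized curve $\eta$ is {\bf regular} with model $W$ if the following hold.
\begin{enumerate}[(R1)]
\item For a.e.\ $t$, the family $(\eta_{t,r})_{r\ge0}$ equidistributes to $W$.
\item For every compact interval $J$,
\[ C_J:=\sup_{N\ge1}\frac1N\int_0^N\!\!\int_JY_r(t)^4\,dt\,dr<\infty.\]
\end{enumerate}
\end{definition}

\begin{proposition}
\label{prop::regular}
For every $\kappa'>4$, area-parameterized space-filling $\SLE_{\kappa'}$ is a.s.\ regular, with its own law as the model.
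\end{proposition}
\begin{proof}
The conditions on the model follow from (S3). Here $c>0$ because $\eta([0,1])$ has positive area.

We claim that the flow $\eta\mapsto\eta_{0,r}$ is ergodic. In the coordinates $z=e^{-s+i\alpha}$, dilations act on $\Fh$ by shifting $s$. The circle average of $\Fh$ is a stationary Brownian motion on $\R/2\pi\chi\Z$. Its other Fourier coefficients in $\alpha$ are stationary Ornstein--Uhlenbeck processes. These processes are independent and each is mixing, so dilations act on $\Fh$ in a mixing way. By (S1), the flow $\eta\mapsto\eta_{0,r}$ is a factor of this action, which proves the claim.

Birkhoff's theorem, applied to a countable convergence-determining family of functions, shows that (R1) a.s.\ holds at $t=0$. Stationarity of increments and Fubini's theorem then give it for a.e.\ $t$. For (R2), we use stationarity of increments and the $L^2$ maximal ergodic inequality \cite{Krengel} to get
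\[ \E[C_J]\le|J|\,\E\left[\sup_{N\ge1}\frac1N\int_0^NY_r(0)^4\,dr\right]\le2|J|\,\E[Y_0(0)^8]^{1/2}<\infty.\qedhere\]
\end{proof}

We define $\Omega_\gamma$ to be the event on which $\eta$ is regular and on which~\eqref{eqn::compatible}, \eqref{eqn::dimension} and the a.s.\ properties of the paths in (S1) and (S4) all hold.

\section{Quadratic variation along a regular curve}
\label{sec::energy}

\subsection{Theorem statement and proof using three lemmas}

There is no randomness in this section apart from the model $W$. We fix a regular curve $\eta$ and a bounded open set $U\subseteq\C$, and we let $T=\eta^{-1}(U)$. For $f\colon U\to\R$ and a clock $m$ on $T$, we define $\CV_m(f)$ by applying~\eqref{eqn::variation} to $f\circ\eta$.

\begin{theorem}
\label{thm::energy}
Let $m$ be any clock on $T$ with $m\ge\Leb$. For every continuous $f\colon U\to\R$,
\[ \CV_m(f)\ge c\int_U|\nabla f|^2.\]
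Equality holds if $f$ is the restriction of a function in $C^1(\C)$.
\end{theorem}

Extend $m$ by Lebesgue measure outside $T$, and let $\theta\colon\R\to\R$ be the inverse of a distribution function of the extension. Then $\theta$ is an increasing homeomorphism, and it is $1$-Lipschitz because $m\ge\Leb$. The set $T'=\theta^{-1}(T)$ is bounded and open. For $u\in\R$ and $r\ge0$, put
\[ z_u=\eta(\theta(u)),\qquad I_r(u)=\theta([u,u+e^{-r}]),\qquad K_r(u)=\eta(I_r(u)).\]
We call $K_r(u)$ a {\bf cell}. Its normalized area and diameter are
\[ \ell(u,r)=e^r|I_r(u)|\in(0,1]\quad\text{and}\quad D(u,r)=e^{r/2}\diam K_r(u).\]
For a function $G(u,r)\ge0$, we write
\[ \avg{G}=\frac1N\int_0^N\!\!\int_{T'}G(u,r)\,du\,dr.\]
Let $G_f(u,r)=e^r\osc(f;K_r(u))^2$ if $I_r(u)\subseteq T$, and let $G_f(u,r)=0$ otherwise. The substitution $\eps=e^{-r}$, $t=\theta(u)$ in~\eqref{eqn::variation} gives
\[ \CV_m(f)=\liminf_{N\to\infty}\avg{G_f}.\]
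Since $\theta$ is absolutely continuous, Lemma~\ref{lem::area} implies that for Borel $F\ge0$,
\begin{equation}
\label{eqn::change}
\int_{T'}F(z_u)\,\theta'(u)\,du=\int_TF(\eta(t))\,dt=\int_UF.
\end{equation}
Let $T'_+$ be the set of $u\in T'$ at which $\theta'(u)$ exists and is positive, and at whose image $t=\theta(u)$ the equidistribution in (R1) holds. Null sets of times pull back to null sets for $\theta'(u)\,du$. Thus $\theta'=0$ a.e.\ on $T'\setminus T'_+$.

The first lemma controls the cells for an arbitrary clock. It shows in particular that cells of small area contribute little.

\begin{lemma}
\label{lem::moment}
There is a constant $C$ such that, for all integers $k\ge0$ and all $N\ge1$,
\[ \avg{D^4\,\one_{\{\ell\le e^{-k}\}}}\le C(k+1)e^{-k}.\]
\end{lemma}

The second lemma identifies the limits. For $f\in C^1(\C)$, define
\[ g^f_{u,r}(s)=e^{r/2}\big(f(z_{u+e^{-r}s})-f(z_u)\big)\quad\text{for}\quad s\in[0,1].\]

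\begin{lemma}
\label{lem::limits}
Let $f\in C^1(\C)$ and let $\rho\colon\C\to\R$ be bounded and continuous.
\begin{enumerate}[(i)]
\item For every $u\in T'_+$, the family $(g^f_{u,r})_{r\ge0}$ equidistributes in $C([0,1])$ to $\theta'(u)^{1/2}\,|\nabla f(z_u)|\,\re W$.
\item As $N\to\infty$, we have $\avg{G_f}\to c\int_U|\nabla f|^2$ and $\avg{D^2\rho(z_u)^2}\to c'\int_U\rho^2$.
\end{enumerate}
\end{lemma}

The third lemma turns information along the curve into information in the plane.

\begin{lemma}
\label{lem::sobolev}
If $f\colon U\to\R$ is continuous and $\CV_m(f)<\infty$, then the distributional gradient of $f$ is in $L^2(U)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm::energy}]
The equality for $f\in C^1(\C)$ is part of Lemma~\ref{lem::limits}(ii). For the inequality we may assume that $\CV_m(f)<\infty$, so that $\nabla f\in L^2(U)$ by Lemma~\ref{lem::sobolev}.

We use the Lusin-type theorem for Sobolev functions \cite[Section~6.6]{EG}, after multiplying $f$ by a cutoff. It provides $f_1\in C^1(\C)$ such that the set $B=\{z\in U:f(z)=f_1(z)\}$ has $|U\setminus B|$ as small as we like. We have $\nabla f=\nabla f_1$ a.e.\ on $B$.

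Let $A=\{u\in T':z_u\in B\}$, and let $u\in A\cap T'_+$ be a density point of $A$. Fix $\delta>0$. For all large $r$ we have $I_r(u)\subseteq T$, and the set $\{s\in[0,1]:u+e^{-r}s\in A\}$ is $\delta$-dense in $[0,1]$. The functions $f$ and $f_1$ agree at the corresponding points of $K_r(u)$. Therefore, for all large $r$,
\[ G_f(u,r)\ge H_\delta\big(g^{f_1}_{u,r}\big)\quad\text{where}\quad H_\delta(g)=\Big(\osc(g;[0,1])-2\sup_{|s-s'|\le\delta}|g(s)-g(s')|\Big)_+^2.\]
The functional $H_\delta$ is continuous and non-negative, and it increases to $\osc(g;[0,1])^2$ as $\delta\downarrow0$. Applying Lemma~\ref{lem::limits}(i) and then letting $\delta\downarrow0$, we get
\[ \liminf_{N\to\infty}\frac1N\int_0^NG_f(u,r)\,dr\ge c\,\theta'(u)\,|\nabla f_1(z_u)|^2.\]
This holds for a.e.\ $u\in A\cap T'_+$. Fatou's lemma and~\eqref{eqn::change} give
\[ \CV_m(f)\ge c\int_B|\nabla f_1|^2=c\int_B|\nabla f|^2.\]
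The result follows by letting $|U\setminus B|\to0$.
\end{proof}

\subsection{Proof of the moment bound}

\begin{proof}[Proof of Lemma~\ref{lem::moment}]
Let $J$ be a compact interval which contains the $1$-neighborhood of $T$. It contains $I_r(u)$ for all $u\in T'$ and $r\ge0$. For an integer $j\ge0$, let $E_j=\{e^{-j-1}<\ell\le e^{-j}\}$.

Suppose that $(u,r)\in E_j$. Then $I_r(u)\subseteq[t-e^{-r-j},t+e^{-r-j}]$ for every $t\in I_r(u)$, and so $D(u,r)\le e^{-j/2}Y_{r+j}(t)$. We take fourth powers and average over $t\in I_r(u)$. Since $|I_r(u)|>e^{-r-j-1}$, this gives
\[ D(u,r)^4\le e^{-2j}\,e^{r+j+1}\int_{I_r(u)}Y_{r+j}(t)^4\,dt.\]
A given $t$ belongs to $I_r(u)$ for a set of $u$ of measure $e^{-r}$. Integrating in $u$, we obtain
\[ \int_{T'}D(u,r)^4\,\one_{E_j}\,du\le e^{1-j}\int_JY_{r+j}(t)^4\,dt.\]
By (R2), for $N\ge1$ we have
\[ \avg{D^4\one_{E_j}}\le e^{1-j}\,\frac{N+j}{N}\,C_J\le e^{1-j}(1+j)\,C_J.\]
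Summing over $j\ge k$ completes the proof.
\end{proof}

\subsection{Proof of the convergence lemma}

\begin{proof}[Proof of Lemma~\ref{lem::limits}]
Fix $u\in T'_+$, and write $t=\theta(u)$ and $\lambda=\theta'(u)$. For $s\in[0,1]$, let
\[ w_r(s)=e^{r/2}(z_{u+e^{-r}s}-z_u)=\eta_{t,r}(a_r(s))\quad\text{where}\quad a_r(s)=e^r\big(\theta(u+e^{-r}s)-t\big).\]
We have $a_r(s)\to\lambda s$ uniformly as $r\to\infty$. By (R1), $w_r$ equidistributes to $W(\lambda\,\cdot)$, which has the law of $\lambda^{1/2}W$. Moreover $g^f_{u,r}=F_r\circ w_r$, where
\[ F_r(x)=e^{r/2}\big(f(z_u+e^{-r/2}x)-f(z_u)\big).\]
The functions $F_r$ converge locally uniformly to $x\mapsto\nabla f(z_u)\cdot x$. Part~(i) follows from the rotation invariance of $W$.

For part~(ii), let $G$ be either $G_f$ or $D^2\rho(z_u)^2$. In both cases $G\le C_0D^2$ for a constant $C_0$. For $u\in T'_+$, what we have just shown implies that $G(u,\cdot)$ equidistributes to a random variable $\Gamma_u$. Its mean is $c\,\theta'(u)|\nabla f(z_u)|^2$ in the first case and $c'\theta'(u)\rho(z_u)^2$ in the second. By~\eqref{eqn::change}, it suffices to prove that $\avg{G}\to\int_{T'_+}\E[\Gamma_u]\,du$.

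For each $M>0$, bounded convergence gives
\[ \avg{(G\wedge M)\one_{T'_+}}\to\int_{T'_+}\E[\Gamma_u\wedge M]\,du.\]
Lemma~\ref{lem::moment} with $k=0$ shows that $\avg{(G-M)_+}\le M^{-1}\avg{G^2}\le CC_0^2/M$, uniformly in $N\ge1$. Letting $M\to\infty$, we obtain the desired limit for $\avg{G\one_{T'_+}}$.

It remains to show that $T'_0=T'\setminus T'_+$ does not contribute. By Cauchy--Schwarz and Lemma~\ref{lem::moment}, for each $k$ we have
\[ \avg{D^2\one_{T'_0}}\le\big(|T'|\,C(k+1)e^{-k}\big)^{1/2}+C^{1/2}\,\avg{\one_{T'_0}\one_{\{\ell>e^{-k}\}}}^{1/2}.\]
For a.e.\ $u\in T'_0$ we have $\ell(u,r)\to\theta'(u)=0$ as $r\to\infty$. So the second term tends to $0$ as $N\to\infty$. The first term tends to $0$ as $k\to\infty$.
\end{proof}

\subsection{Proof of the Sobolev lemma}

\begin{proof}[Proof of Lemma~\ref{lem::sobolev}]
Fix $\rho\in C_c^\infty(U)$ and $\delta>0$ with $2\delta<\dist(\supp\rho,\partial U)$. Let $\rho_\delta(z)$ be the maximum of $|\rho|$ on the closed ball of radius $2\delta$ about $z$. Since $\eta$ is uniformly continuous on compact sets, there is an $r_0$ such that for $r\ge r_0$ every cell $K_r(u)$ which meets $U$ has diameter at most $\delta$.

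Let $r\ge r_0$ and $z\in\supp\rho$, and let $S_z$ be the horizontal segment from $z$ to $z+\delta$. A cell which meets $S_z$ lies within distance $2\delta$ of $z$. In particular it is contained in $U$, and $|\rho(z)|\le\rho_\delta(z_u)$.

For each $v\in[0,e^{-r})$, the cells $K_r(v+ke^{-r})$, $k\in\Z$, cover $\C$. The set $f(S_z)$ is an interval which contains $f(z)$ and $f(z+\delta)$, and it is covered by the images under $f$ of those cells which meet $S_z$. Hence $|f(z+\delta)-f(z)|$ is at most the sum of the oscillations of $f$ on these cells. Averaging over $v$ gives
\[ |f(z+\delta)-f(z)|\le e^{r/2}\int_{T'}G_f(u,r)^{1/2}\,\one_{\{K_r(u)\cap S_z\ne\emptyset\}}\,du.\]
If a cell has diameter $d\le\delta$, then the set of $z$ for which $S_z$ meets it has area at most $d(d+\delta)\le2\delta d$. Multiplying by $|\rho(z)|$ and integrating in $z$, we find that
\[ \int|\rho(z)|\,|f(z+\delta)-f(z)|\,dz\le2\delta\int_{T'}G_f(u,r)^{1/2}\,D(u,r)\,\rho_\delta(z_u)\,du.\]
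The left side does not depend on $r$. We average over $r\in[r_0,N]$, apply Cauchy--Schwarz, and take the lower limit as $N\to\infty$. By Lemma~\ref{lem::limits}(ii),
\[ \frac1\delta\int|\rho(z)|\,|f(z+\delta)-f(z)|\,dz\le2\,\CV_m(f)^{1/2}\Big(c'\int_U\rho_\delta^2\Big)^{1/2}.\]
Moving the difference quotient onto $\rho$ and letting $\delta\to0$ yields
\[ \Big|\int f\,\partial_x\rho\Big|\le2\big(c'\CV_m(f)\big)^{1/2}\|\rho\|_{L^2}.\]
Thus $\partial_xf\in L^2(U)$ by the Riesz representation theorem. The same argument applies to $\partial_yf$.
\end{proof}

\section{Topology determines embedding}
\label{sec::determine}

\subsection{The variational characterization}

\begin{proposition}
\label{prop::variational}
Parts (i)--(iii) of Theorem~\ref{thm::formula} hold for every regular curve, with $c$ as in Definition~\ref{def::regular}.
\end{proposition}
\begin{proof}
For any clock $m_0$, the clock $m_0+\Leb$ dominates both $m_0$ and $\Leb$. So the inequality in~(i) follows from Theorem~\ref{thm::energy}. For the equality, take $m_0=\Leb$ in~\eqref{eqn::energy}.

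The capacity of $A$ in $U$ is the infimum of $\int_U|\nabla f|^2$ over $f\in C_c^\infty(U)$ with $f\ge1$ on $A$. By mollification, the infimum is unchanged if $C_c^\infty(U)$ is replaced by $C_c(U)$. Thus~(ii) follows from~(i).

For~(iii), we may assume that $\CE_U(\psi)<\infty$. By~(i) and invariance of domain, $\psi$ is then a homeomorphism of class $W^{1,2}_{\mathrm{loc}}$ onto an open set. Let $O$ be a component of $U$. For such a homeomorphism, the Jacobian $|\partial\psi|^2-|\ol\partial\psi|^2$ does not change sign on $O$, and the integral of its absolute value is $|\psi(O)|$ \cite[Section~3.3]{AIM}. Replacing $\psi$ by $\ol\psi$ on $O$ if necessary, assume that the Jacobian is non-negative. Then
\[ \int_O\big(|\nabla\re\psi|^2+|\nabla\im\psi|^2\big)=2\int_O\big(|\partial\psi|^2+|\ol\partial\psi|^2\big)=2|\psi(O)|+4\int_O|\ol\partial\psi|^2.\]
Summing over $O$ and using~(i) proves the inequality. In the case of equality we have $\ol\partial\psi=0$ a.e.\ on $O$, so $\psi$ is holomorphic there by Weyl's lemma.
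\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm::formula}]
The functional $\CE$ does not depend on the parameterization of the curve, so we may compute it using $\eta$. Parts (i)--(iii) then follow from Propositions~\ref{prop::regular} and~\ref{prop::variational}. By~(i), the maps $az+b$ and $a\ol z+b$ attain the ratio $2c$ for every $U$. By~(iii), any other minimizer is also a conformal or anticonformal homeomorphism of $\C$, and so it has one of these two forms.
\end{proof}

\subsection{Conjugacies are conformal}

\begin{proposition}
\label{prop::conjugacy}
Let $\eta$ and $\wt\eta$ be regular curves, possibly with different models. Every conjugacy from $\eta$ to $\wt\eta$ is conformal or anticonformal on each component of its domain.
\end{proposition}
\begin{proof}
Let $\phi$ be a conjugacy. The claim is local, so we may restrict $\phi$ to a ball $U$ whose closure lies in its domain. Then $\wt U=\phi(U)$ is bounded. Let $\CE,\wt\CE$ be the functionals of the two curves and let $c,\wt c$ be their constants.

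The time change $\sigma$ induces an order-preserving bijection between clocks on $\eta^{-1}(U)$ and clocks on $\wt\eta^{-1}(\wt U)$. Therefore $\CE_U(f\circ\phi)=\wt\CE_{\wt U}(f)$ for every continuous $f$. We take $f$ to be the identity map of $\wt U$. Proposition~\ref{prop::variational}, applied to both curves, gives
\begin{equation}
\label{eqn::compare}
2c\,|\wt U|\le\CE_U(\phi)=\wt\CE_{\wt U}(\mathrm{id})=2\wt c\,|\wt U|.
\end{equation}
Hence $c\le\wt c$. The same argument applied to $\phi^{-1}$ gives $\wt c\le c$. So equality holds in~\eqref{eqn::compare}, and Proposition~\ref{prop::variational} shows that $\phi$ is conformal or anticonformal on $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm::local}]
The first assertion follows from Proposition~\ref{prop::conjugacy}. A conjugacy takes the multiple points of $\eta'$ in $U$ onto those of $\wt\eta'$ in $\wt U$. It is locally bi-Lipschitz by the first assertion, so~\eqref{eqn::dimension} implies that $\gamma=\wt\gamma$.
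\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm::main}]
By~\eqref{eqn::compatible}, (ii) implies~(i). Suppose that~(i) holds. Both curves are proper surjections, hence quotient maps. By~\eqref{eqn::compatible}, $\sigma$ therefore descends to a homeomorphism $\phi$ of $\C$ with $\phi\circ\eta'=\wt\eta'\circ\sigma$. Theorem~\ref{thm::local} now gives~(ii) and $\gamma=\wt\gamma$.

Suppose further that $\sigma$ is increasing and takes $\sim_L$ to $\sim_{\wt L}$. We must show that $\phi$ preserves orientation. The set of record minimum times of $L|_{[t,\infty)}$ is
\[ \CS_t=\{u\ge t: u\sim_Ls\text{ for some }s\le t\}.\]
So $\sigma(\CS_t)=\wt\CS_{\sigma(t)}$. Let $\beta_t$ be the path traced by $\eta'$ on $\CS_t$.

Choose a class $s_1<s_2<s_3$ of $\sim_L$ with three elements, which corresponds to a local minimum of $L$ at $s_2$. For $t_1\in(s_1,s_2)$ and $t_2\in(s_2,s_3)$, the paths $\beta_{t_1}$ and $\beta_{t_2}$ merge at $\eta'(s_2)$. The final portions of these paths before they merge do not depend on $t_1,t_2$, and neither does their common continuation. We may thus take $t_1,t_2$ to be hitting times of rational points. Then (S1) and (S4) show that $\beta_{t_1}$ merges into $\beta_{t_2}$ on its right side.

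The same conclusion holds in the second sample for the class $\sigma(s_1)<\sigma(s_2)<\sigma(s_3)$. The map $\phi$ takes the first configuration to the second, so it does not exchange left and right.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor::chordal}]
Let $H=\C\setminus\eta'((-\infty,0])$, and let $g\colon H\to\HH$ be a conformal map, determined by the past, which fixes $0$ and $\infty$. By (S2), $g\circ\eta'|_{[0,\infty)}$ is a chordal $\SLE_{\kappa'}$. The curves which arise in this way from outcomes in $\Omega_\gamma$ form a set of full measure. Given $\phi$ as in the statement, $\wt g^{-1}\circ\phi\circ g\colon H\to\wt H$ is a conjugacy. By Theorem~\ref{thm::local}, $\kappa'=\wt\kappa'$ and $\phi$ is a conformal or anticonformal automorphism of $\HH$. It fixes $0$ and $\infty$, so it has the stated form.
\end{proof}

\subsection{No piece occurs twice}

Let $\CM$ be the set of local minimum times of $L$. It is countable and dense, and $t\in\CM$ if and only if there exist $s_1<t<s_3$ with $s_1\sim_Lt\sim_Ls_3$.

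\begin{lemma}
\label{lem::iso}
For outcomes in $\Omega_\gamma$ and $\Omega_{\wt\gamma}$, let $\sigma\colon J\to\wt J$ be an isomorphism. There is a non-empty open set $U\subseteq\C$ such that $T_0=(\eta')^{-1}(U)$ is contained in $J$ and $\sigma|_{T_0}$ descends to a conjugacy on $U$. Moreover, $\sigma(\CM\cap T_0)\subseteq\wt\CM$.
\end{lemma}
\begin{proof}
Let $T$ be the preimage under $\eta'$ of the interior of $\eta'(J)$. If some $t\notin J$ belonged to $T$, then an interval disjoint from $J$ would be mapped into $\eta'(J)$, contrary to Lemma~\ref{lem::area}. So $T\subseteq J$. The boundary of $\eta'(J)$ is contained in the image of the closure of $\R\setminus J$, so it is a null set by the same lemma. Hence $T$ is open and dense in $J$.

Define $\wt T$ in the same way, and let $T_0=T\cap\sigma^{-1}(\wt T)$. This set is open and non-empty. If $t\in T_0$, then the $\equiv$-class of $t$ lies in $J$, and any two of its elements are linked by a chain of $\sim_L$ and $\sim_R$ steps inside the class. So $\sigma$ maps this class into the class of $\sigma(t)$, and by symmetry onto it. It follows that $T_0$ and $\sigma(T_0)$ are open unions of classes, and that $\sigma$ descends to a homeomorphism between their images. The last claim follows from the description of $\CM$ given above.
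\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm::pieces}]
We treat the two assertions together. In the first, the two samples are equal. In the second, they are independent. The idea is that the past of the curve leaves only countably many candidates for the conjugacy, and that none of them can predict the future.

Fix $q\in\Q^2$, and let $\tau$ be the time at which $\wt\eta'$ hits $q$. Let $\CF$ be generated by $\wt h$, by the curve $\wt\eta'$ up to time $\tau$, and, in the independent case, by the entire first sample. Put $\wt\CM^-=\wt\CM\cap(-\infty,\tau)$. Put $\CM^-=\wt\CM^-$ when the samples are equal, and $\CM^-=\CM$ when they are independent. The points visited at these times, and the segments between them, are determined by $\CF$.

\medskip
\noindent\emph{Step 1. Countably many candidates.}
Let $\CH$ be the set of pairs $(B,\phi)$ with the following properties. The set $B$ is an open ball with rational center and radius, $\phi\colon B\to\C$ is injective and conformal or anticonformal, and there exist $a<b$ in $\CM^-$ and $\wt a<\wt b$ in $\wt\CM^-$ such that
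\[ \eta'([a,b])\subseteq B,\qquad\phi(\eta'([a,b]))=\wt\eta'([\wt a,\wt b]),\qquad\phi\big(\eta'(\CM^-\cap(a,b))\big)\subseteq\wt\eta'(\wt\CM^-).\]
Then $\CH$ is determined by $\CF$. We claim that it is countable.

Fix $B,a,b,\wt a,\wt b$, and a component $O$ of the interior of $\eta'([a,b])$. The set $\eta'(\CM^-\cap(a,b))$ is dense in $O$. Choose two distinct points of it in $O$ which are so close that they are joined by a unique shortest hyperbolic geodesic of $O$. There are countably many possibilities for their images. Suppose that $\phi_1$ and $\phi_2$ have the same orientation and agree at both points. They both map $O$ onto the same component of the interior of $\wt\eta'([\wt a,\wt b])$. So $\phi_2^{-1}\circ\phi_1$ is a conformal automorphism of $O$, and it fixes the geodesic pointwise. Hence $\phi_1=\phi_2$, which proves the claim.

\medskip
\noindent\emph{Step 2. The candidates miss the future multiple points.}
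By Step~1, the set
\[ Z=\bigcup_{(B,\phi)\in\CH}\phi\big(B\cap\eta'(\CM^-)\big)\]
is countable and determined by $\CF$. We condition on $\CF$ and apply (S2), recalling that the unparameterized curve is independent of $\wt h$. This shows that a.s.\ no point of $Z\setminus\wt\eta'((-\infty,\tau])$ is a multiple point of $\wt\eta'$. (The exceptional event is a projection of a Borel set, so it is universally measurable and its probability can be computed by conditioning.) We may assume that this holds for all $q\in\Q^2$.

\medskip
\noindent\emph{Step 3. Conclusion.}
Suppose that $\sigma\colon J\to\wt J$ is an isomorphism. When the samples are equal, suppose that it is not the identity. In that case, by inverting $\sigma$ if necessary and shrinking $J$, we may assume that $J$ lies entirely before $\wt J$.

Let $\phi$ be the conjugacy on $U$ given by Lemma~\ref{lem::iso}. Choose a rational ball $B\subseteq U$, an interval $(t_1,t_2)\subseteq(\eta')^{-1}(B)$, and a rational point $q$ whose hitting time is $\tau=\sigma(t_*)$ for some $t_*\in(t_1,t_2)$. In both cases $\CM\cap J\subseteq\CM^-$. Take $a<b$ in $\CM\cap(t_1,t_*)$. Theorem~\ref{thm::local} and Lemma~\ref{lem::iso} show that $(B,\phi|_B)\in\CH$, with $\wt a=\sigma(a)$ and $\wt b=\sigma(b)$.

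The set of $t\in(t_*,t_2)$ with $\wt\eta'(\sigma(t))\notin\wt\eta'((-\infty,\tau])$ is open, and it is non-empty by Lemma~\ref{lem::area}. So it contains some $t\in\CM$. The point $\phi(\eta'(t))=\wt\eta'(\sigma(t))$ belongs to $Z$ and lies outside the past. It is also a multiple point of $\wt\eta'$, because $\sigma(t)\in\wt\CM$. This contradicts Step~2.
\end{proof}

\section{Open questions}
\label{sec::questions}

The results above cover the whole range of parameters in which the mating of CRTs is defined. They do not address the following questions.

\begin{problem}
Fix $\kappa'\in(4,8)$. Is every homeomorphism between two typical samples of nested $\CLE_{\kappa'}$ conformal or anticonformal?
\end{problem}

We expect that it is. To apply Theorem~\ref{thm::local}, one would have to recover the space-filling exploration from the loops in a topological manner, and to deal with the fact that a homeomorphism might send its root to an exceptional point.

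\begin{problem}
The formula~\eqref{eqn::energy} takes a limit over all clocks. Is there a sequence of finite graphs, constructed from the topological mating by a combinatorial subdivision rule, whose Tutte embeddings converge to the conformal embedding?
\end{problem}

\begin{problem}
For $\kappa'\in(4,8)$, does the topological type of the ordinary, non-space-filling $\SLE_{\kappa'}$ curve determine $\kappa'$?
\end{problem}

\end{document}
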